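# Isoperimetry, the canonical foliation and renormalized volume of asymptotically hyperbolic manifolds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isoperimetric problem for large volumes in asymptotically hyperbolic manifolds with scalar curvature at least $-n(n-1)$ and positive mass. The result holds in every dimension $n\ge3$ and for every decay rate $\tau>n/2$. The minimizers are unique, and their boundaries form a constant mean curvature foliation centered at the center of mass. The main tool is a sharp inequality for regions asymptotic to horoballs. It also proves that the renormalized volume, and more generally the volume-renormalized mass, is nonnegative in all dimensions.

## 1. Introduction

### Setting

Let $n\ge3$, let $(\mathbb H^n,b)$ be hyperbolic space, fix a point $o$, and put $r=d(o,\cdot)$. Throughout, $(M^n,g)$ is smooth, connected and complete, with compact and possibly empty boundary. It need not be spin or orientable. There is a compact set $K$ with $M\setminus K=\mathbb H^n\setminus\bar B_{R_0}(o)$, and $h=g-b$ satisfies
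$$|h|+|\nabla h|+|\nabla^2h|=O(e^{-\tau r}).$$
Put $M_R=K\cup\{r\le R\}$. We use three conditions.

- **(V)** $\tau>\frac{n-1}2$ and $R_g+n(n-1)\in L^1$.
- **(M)** $\tau>\frac n2$ and $R_g+n(n-1)=O(e^{-\upsilon r})$ for some $\upsilon>n$.
- **(E)** $R_g\ge-n(n-1)$, and $\partial M$ has mean curvature at most $n-1$ for the normal pointing into $M$.

Mean curvature means the divergence of the normal. Set
$$U(f)=f(\operatorname{div}h-\nabla\operatorname{tr}h)-h(\nabla f)+(\operatorname{tr}h)\nabla f .$$
Under (V), the *volume-renormalized mass* [DKM] is
$$m_{VR}=\lim_{R\to\infty}\Big(\int_{r=R}U(1)\cdot\partial_r+2(n-1)\big(\operatorname{vol}_gM_R-\operatorname{vol}_bB_R\big)\Big).$$
For $\tau>n-1$ this is $2(n-1)$ times the renormalized volume.

Under (M), the *mass* [CH] is the functional $\mathfrak m(V)=\lim\int_{r=R}U(V)\cdot\partial_r$ on solutions of $\nabla^2V=Vb$. It is *future timelike* if $\mathfrak m(V)=\mu V(\mathbf c)$ for some $\mu>0$ and $\mathbf c\in\mathbb H^n$. The point $\mathbf c$ is the center of mass [CCS]. By the positive mass theorem, this is automatic if (E) holds, $\partial M=\emptyset$ and $M\neq\mathbb H^n$; see [HKLZ], where more derivatives are assumed to decay.

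Attach a compact manifold $O$ along $\partial M$ and extend $g$ over it. A *region* is a finite perimeter set $\Omega\supset O$. We write $P(\Omega)$ for its perimeter and $|\Omega|$ for the volume of $\Omega\cap M$. Let $I(v)=\inf\{P(\Omega):|\Omega|=v\}$. The hyperbolic ball of volume $v$ has radius $\sigma(v)$ and perimeter $I_b(v)$.

### Previous results

*Foliations.* For $n=3$, Rigger [Ri] and Neves–Tian [NT] constructed the canonical foliation by constant mean curvature (CMC) spheres. Nerz [N] extended it to timelike mass and $\tau>5/2$. He noted the gap to the rate $\tau>3/2$ at which the mass is defined.

*Isoperimetry.* For $n=3$, $\tau=3$ and $R_g\ge-6$, Chodosh [Ch] proved that large isoperimetric regions exist. The best uniqueness theorem is due to Chodosh–Eichmair–Shi–Zhu [CESZ]. It requires $n=3$ and that $g$ be Schwarzschild–anti-de Sitter up to $O(e^{-5r})$. The asymptotically flat case with $n=3$ is treated in [CESY].

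*Volume.* For $n=3$, positivity was proved in increasing generality in [BC, Ch, DKM, KOP, McC]. For $n\ge4$, perturbative and conformal results were known [DKM]. McCormick's proof [McC] goes through Schoen's volume conjecture for closed hyperbolic manifolds, which is open for $n\ge4$.

### New results

**Theorem A.** *Assume (M) and (E), and that the mass is future timelike. Then for all sufficiently large $v$:*

1. *There is exactly one isoperimetric region $\Omega_v$ of volume $v$.*
2. *The boundaries $\partial\Omega_v$ are smooth, strictly volume-preserving stable CMC spheres. They smoothly foliate the complement of a compact set, and $\sup_{\partial\Omega_v}|d(\mathbf c,\cdot)-\sigma(v)|\to0$.*
3. $\displaystyle I(v)=I_b(v)-\tfrac12m_{VR}+\frac{\mu+o(1)}{2\sinh\sigma(v)}$.

**Theorem B.** *Assume (V) and (E). Then $m_{VR}+2\operatorname{area}(\partial M)\ge0$. In particular, $m_{VR}\ge0$ if $\partial M=\emptyset$.*

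*Suppose further that $\partial M=\emptyset$ and, as in [DKM], that $h\in C^{2,\alpha}_\tau$ and $g$ is $C^{2,\alpha}$ conformally compact with round conformal infinity. Then $m_{VR}=0$ only for $\mathbb H^n$.*

The scalar curvature bound cannot be dropped from Theorem A [Ch, §10]. The foliation, however, exists without it.

**Theorem C.** *Assume (M) and that the mass is future timelike. If $R$ is large, then statements 1–3 hold for the isoperimetric problem among regions containing $M_R$.*

This closes the gap noted by Nerz for future timelike mass, in all dimensions. We do not address uniqueness among all stable CMC spheres.

### Main cited inputs

**(Band)** For every $k$ and $c>0$, the following manifolds have bounded width: compact oriented $k$-manifolds with scalar curvature at least $c$ and a boundary-preserving map of nonzero degree to $T^{k-1}\times[-1,1]$. Width is the distance between the two sides. This is due to Gromov [G], using [SY2]. See [J, Theorem A.4] for another proof in all dimensions.

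**(LG)** Let $\Delta\subset S^{n-1}$ be a convex domain of diameter less than $\pi$. Then its relative isoperimetric profile is at least $\kappa\mathcal I$ for some $\kappa>1$. Here $\mathcal I$ is the profile of $S^{n-1}$, and both measures are normalized to have mass one. This is the Bérard–Besson–Gallot inequality, in the form [CMS, Theorem 4.2].

## 2. Tools

### Conventions

Lowering $\tau$, we assume $\tau<n-1$, and under (M) also $2\tau\le\min(\upsilon,n+2)$. Whenever we use (M), the mass is future timelike and the chart is chosen so that $\mathbf c=o$.

Let $\omega=(\cosh r)^{-\tau}$, extended over $K\cup O$ with values in $(0,1]$. Then $\omega^2$ is integrable, and we put $\langle E\rangle=\int_E\omega^2dV_g$.

We write $E$ for the complement of $\Omega$ and $\Sigma$ for their common boundary. The unit normals of $\Sigma$ for $b$ and $g$, pointing into $E$, are $\nu$ and $\nu_g$. Unmarked operations refer to $b$.

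For $p\in\mathbb H^n$ put $t=d(p,\cdot)$, $s=\sinh t$ and $V=\cosh t$. For $p$ at infinity, let $t$ be the Busemann function that vanishes at $o$ and increases away from $p$, and put $s=V=e^t$. In both cases let
$$N=\nabla t,\qquad H_p=\operatorname{div}N=(n-1)V/s .$$
Then $\nabla V=sN$ and $\nabla^2V=Vb$. The symbol $\perp$ denotes the component orthogonal to $N$. Constants do not depend on $p$. We use the following observation repeatedly.

$(\ast)$ *Where $\Sigma$ is $C^1$ with $|\nu-N|\le\epsilon$, a unit speed curve with $\gamma'\cdot N>\epsilon$ cannot leave $E$. Along geodesics $\gamma'\cdot N$ is nondecreasing, since $t$ is convex.*

### Almost minimizers

A set $E$ is a *$\Lambda$-minimizer* if changing it inside a unit ball lowers its perimeter by at most $\Lambda$ times the volume of the change. We use these standard facts [Ma].

- $\Lambda$-minimizers satisfy uniform volume and area density bounds. In particular $\int_\Sigma\omega^2\le C\langle E\rangle$, and $E$ avoids any given compact set when $\langle E\rangle$ is small.
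- They are compact in $L^1_{loc}$. Boundaries converge locally in Hausdorff distance, and in $C^1$ where the limit is smooth.
- A boundary point touched by a ball from one side is regular.
- Imposing a smooth obstacle of bounded geometry only changes $\Lambda$.

**Lemma 2.1.** *Given $\Lambda$ and $\epsilon$, there is $\epsilon'>0$ with the following property. Let $E$ be a $\Lambda$-minimizer for a metric $\epsilon'$-close to $b$ in $C^2(B_1(x))$, where $x\in\Sigma$. Suppose that either*

*(i) $\int_{\Sigma\cap B_1(x)}|\nu-N|^2<\epsilon'$, or*

*(ii) $\int_{\Sigma\cap B_1(x)}|\nu^\perp|^2<\epsilon'$, and enlarging $\Omega$ never lowers its perimeter.*

*Then $\Sigma$ is $C^1$ near $x$ and $|\nu-N|(x)<\epsilon$.*

*Proof.* Take a limit of counterexamples, after moving $x$ to a fixed point by isometries. In the limit $\nu=\pm N$ almost everywhere, so the boundary consists locally of level sets of $t$. The density bounds keep these from accumulating, and the bound on mean curvature keeps them away from $p$. The sign is $+$: in case (i) by assumption, and in case (ii) because the mean curvature is nonnegative. The $C^1$ convergence gives a contradiction. ∎

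### A stability inequality that is uniform in the volume

The next lemma is in the spirit of [FJ, BDS]. The point is that its constant does not depend on the volume. The symmetrization follows Ros [Ro].

**Lemma 2.2.** *For every bounded finite perimeter set $\Omega\subset\mathbb H^n$ there is $p\in\mathbb H^n$ with*
$$\int_{\partial\Omega}|\nu^\perp|^2\le C(n)\big(P_b(\Omega)-I_b(|\Omega|_b)\big).$$

*Proof.* Let $a_0,\dots,a_n\in S^{n-1}$ be the vertices of a regular simplex, and let $\Delta_i$ be their Voronoi cells. The cells are congruent and convex, and $a_i\cdot\theta\ge1/n$ on $\Delta_i$.

Use the ball model to identify all unit tangent spheres with $S^{n-1}$. Let $C_i(p)$ be the geodesic cone over $\Delta_i$ with vertex $p$. The vector field $\sum_i|\Omega\cap C_i(p)|_b\,a_i$ points inward near the boundary of the ball, since there $\Omega$ is seen in directions close to $-p$. So it vanishes at some $p$. At this point the $n+1$ volumes are equal.

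Fix $i$, and let $m(t)$ be the fraction of $\{t\}\times\Delta_i$ that lies in $\Omega$. Let $\Omega^*$ be the set whose slices are coaxial caps filling the fraction $m(t)$ of the full spheres. Then $|\Omega^*|_b=|\Omega|_b$.

Let $\alpha(t),\gamma(t)$ be $C^1$, with $\gamma\ge0$ and $\alpha^2+\gamma^2\le1$. The divergence theorem, the coarea formula and (LG) give
$$(n+1)\int_{\partial\Omega\cap\operatorname{int}C_i}\sqrt{(\nu\cdot N)^2+\kappa^{-2}|\nu^\perp|^2}\ \ge\ |S^{n-1}|\int\big[(\alpha s^{n-1})'m+\gamma s^{n-2}\mathcal I(m)\big]dt .$$
The supremum of the right side is $P_b(\Omega^*)\ge I_b(|\Omega|_b)$. Sum over $i$, and bound the square root by $1-\frac12(1-\kappa^{-2})|\nu^\perp|^2$. ∎

### A band lemma allowing singular boundary

**Lemma 2.3.** *Let $W$ be a relatively compact open set in an oriented Riemannian $n$-manifold. Suppose $\partial W$ is the disjoint union of a compact set $\partial_+$ and a smooth closed hypersurface $\partial_-$. Suppose also that some map $\bar W\to T^{n-1}$ has nonzero degree on $\partial_-$. Then there is no smooth function $\lambda$ such that:*

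*(a) $R+\frac n{n-1}\lambda^2-2|\nabla\lambda|>0$ on $\bar W$;*

*(b) near each point of $\partial_\pm$ touched by a ball in $W$, the boundary is smooth with outward mean curvature at least $\pm\lambda$.*

*Proof.* We use the regularized Jang equation of Schoen–Yau [SY1], with barriers as in [Ei]. As in [BW], we keep the regularization parameter positive.

Let $d_\pm$ be the distance to $\partial_\pm$. Perturb $\lambda$ so that (b) is strict. By Riccati comparison, there are small $d_0,\delta>0$ such that
$$\Delta d_\pm\le\mp\lambda-3\delta\quad\text{on }W\cap\{d_\pm\le4d_0\}.$$
This holds in the sense of upper barriers that are smooth distance functions. We may decrease $\delta$ freely.

Embed a neighborhood of $\bar W$ in a closed manifold. Let $S$ be a smooth function that equals $\pm S_0$ on $\{d_\pm\le2d_0\}$, satisfies $\pm S\ge0$ on $\{d_\pm<3d_0\}$, and vanishes elsewhere. For $\epsilon>0$, solve
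$$\mathcal L f+S=\epsilon f,\qquad \mathcal Lf:=\operatorname{div}\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}-\lambda-\frac{\lambda}{(n-1)(1+|\nabla f|^2)} .$$
Here $\mathcal L$ is Jang's operator for the tensor $\lambda g/(n-1)$. The maximum principle gives $\epsilon|f|+\epsilon|\nabla f|\le C_0$, so the continuity method of [SY1] gives a smooth solution.

Let $y\in W$ satisfy $d_+(y)=d_0$. The function $\sqrt{d_0^2-d(y,\cdot)^2}-f$ has an interior maximum $y'$ in $B_{d_0}(y)$. At $y'$ we have $\mathcal Lf\ge-C$, with $C$ independent of $S_0$ and $\epsilon$. For large $S_0$ this gives $\epsilon f(y)\ge\epsilon f(y')\ge1$.

Choose $\psi$ with $\psi'<0$, $\psi(d_0)=2\delta$, $\psi(3d_0)>\delta$ and $\psi(4d_0)<-C_0$. On $\{d_0\le d_+\le4d_0\}$,
$$\mathcal L(\psi(d_+)/\epsilon)\ge3\delta-O(\epsilon^2)$$
in the barrier sense. By comparison, $\epsilon f\ge\psi(d_+)$ there for small $\epsilon$. Hence $\epsilon f>\delta$ on $\{d_+=3d_0\}$. Symmetrically, $\epsilon f<-\delta$ on $\{d_-=3d_0\}$.

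Let $\Gamma$ be the graph of $f$ over $W\cap\{d_\pm\ge3d_0\}\cap\{|\epsilon f|\le\delta\}$. For compactly supported $u$, the Schoen–Yau identity [SY1, §2] gives
$$\int_\Gamma2|\nabla u|^2+R_\Gamma u^2\ge\int_\Gamma\Big(R+\tfrac n{n-1}\lambda^2-2|\nabla\lambda|+\frac{2\epsilon|\nabla f|^2}{\sqrt{1+|\nabla f|^2}}-C\delta\Big)u^2\ge c\int_\Gamma u^2 .$$
Here $C$ depends only on $n$ and $\sup|\lambda|$. So for small $\delta$, the constant $c$ is positive and independent of $\epsilon$.

Let $\Gamma'\subset\Gamma$ be the part between two regular levels of $f$ close to $\pm\delta/(2\epsilon)$. First Dirichlet eigenfunctions of a slightly larger domain give $u>0$ on $\Gamma'$ with $R_\Gamma-2\Delta u/u\ge c$. The left side is the scalar curvature of $g_\Gamma+u^2d\theta^2$ on $\Gamma'\times S^1$.

The levels of $f$ are homologous to $\partial_-$. So some component of $\Gamma'\times S^1$ maps with nonzero degree to $T^n\times[-1,1]$. Its width is at least $\delta/(2\epsilon)$. For small $\epsilon$ this contradicts (Band). ∎

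## 3. Approximate calibrations

We correct $N$ to a field whose divergence has an integrable error, even though $h$ itself need not be integrable.

Extend the tensor $h$ smoothly to $\mathbb H^n$, and put
$$D=\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h+(n-1)\operatorname{tr}h.$$
On the end, $D=R_g+n(n-1)+O(\omega^2)$. Direct computation gives
$$\operatorname{div}U(V)=VD,\qquad\operatorname{div}U(1)=D-(n-1)\operatorname{tr}h. \tag{1}$$
Define $j=1$ on $K$, and $j\,dV_g=dV_g-(1+\frac12\operatorname{tr}h)dV_b$ on the end. Then $j=O(\omega^2)$. With $c_0=\int_Mj\,dV_g-\int_{B_{R_0}}(1+\frac12\operatorname{tr}h)$, equation (1) gives
$$m_{VR}=\int D+2(n-1)c_0,\qquad\mathfrak m(V)=\int VD. \tag{2}$$

**The field $T$.** We choose a continuous field $T$ with $\operatorname{div}T=VD$ and $|T|\le CV\omega$, and put $q^0=T\cdot N/(2V)$. Divergences are understood as distributions.

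Under (V) we need only $p$ at infinity. Take $T=2Vq^0N$, where
$$q^0=\tfrac12\int_{-\infty}^te^{-n(t-t')}D\,dt'$$
along the flow lines of $N$. By Fubini's theorem, $q^0\in L^1$ and $\int q^0=\frac12\int D$.

Under (M), let $\phi$ be a positive multiple of $(\cosh r)^{-n}$. The tensor $2\phi b$ has
$$U_\phi(V)=2(n-1)(\phi\nabla V-V\nabla\phi),\qquad D_\phi=2n(n^2-1)\phi/\cosh^2r.$$
Since $\mathbf c=o$ and $\mu>0$, we can choose the multiple so that $\int V(D-D_\phi)=0$ for every $V$. Outside a compact set define
$$T'=-\Big(\sinh^{1-n}r\int_r^\infty V(D-D_\phi)\sinh^{n-1}r'\,dr'\Big)\partial_r .$$
Because the total integral vanishes, $T'$ extends to $\mathbb H^n$, linearly in $V$, with $\operatorname{div}T'=V(D-D_\phi)$. Since $|\nabla V|\le V$ and $2\tau>n$, we have $|T'|\le CV\omega^2$. Take $T=U_\phi(V)+T'$. Then
$$q^0=(n-1)\phi\big(s/V+n\tanh r\;N\cdot\partial_r\big)+O(\omega^2). \tag{3}$$
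For $p$ at infinity, again $\int q^0=-\frac12\int T\cdot\nabla V^{-1}=\frac12\int D$.

**The field $A$.** The field $W=U(V)-T$ is divergence free. Put
$$\mathcal Z_pW=-s^{2-n}\int^t s^{n-2}W^\perp dt',$$
integrating from $p$ with parallel transport. Writing $\operatorname{div}W=0$ in polar or horospherical coordinates shows that $\operatorname{div}\mathcal Z_pW=W\cdot N$. Define
$$Y=\tfrac12\big((\operatorname{tr}h)N-h(N)\big)=\frac{U(V)-VU(1)}{2s},\qquad Z=\frac{\mathcal Z_pW}{2V},\qquad A=Y+Z .$$
Since $\tau<n-1$, we have $|A|\le C\omega$. Also $A\cdot N=\frac12\operatorname{tr}_{N^\perp}h$. By (1),
$$\operatorname{div}Y=\tfrac12H_p\operatorname{tr}h-\tfrac12U(1)\cdot N-\tfrac Vs\,Y\cdot N.$$
Substitute $U(1)=(U(V)-2sY)/V$ and add $\operatorname{div}Z=W\cdot N/(2V)$. This yields
$$\operatorname{div}A=\tfrac12H_p\operatorname{tr}h-q^0-\frac{V^2-s^2}{sV}\,A\cdot N. \tag{4}$$

**The field $X$.** On any hypersurface,
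$$dA_g=\big(1+A\cdot\nu+O(\omega|\nu-N|+\omega^2)\big)dA_b.$$
Put $\bar X=\chi(1-C_1\omega^2)(N+A)$. Here $C_1$ is large, and $\chi$ is a cutoff that vanishes on a large compact set and equals 1 near infinity. Define $X$ by $X\,dV_g=\bar X\,dV_b$. Then $|X|_g<1$, and on the end
$$\big(1-g(X,\nu_g)\big)\frac{dA_g}{dA_b}=\tfrac12|\nu-N|^2+O(\omega|\nu-N|+\omega^2). \tag{5}$$
By the choice of $C_1$, this quantity is also comparable to $|\nu-N|^2+\omega^2$. We write
$$\mathcal E(E)=\int_\Sigma\big(1-g(X,\nu_g)\big)\,dA_g .$$

Let $G=N+A-\bar X$. Then $G=O(\omega^2)$ and $\int_{\mathbb H^n}\operatorname{div}G=0$. Define $q$ on $M$ by
$$q\,dV_g=(n-1)j\,dV_g+1_{M\setminus K}(q^0+\operatorname{div}G)\,dV_b .$$
On the end, $q=q^0+O(\omega^2H_p)$. Integrals of $q$ and $j$ are always taken with $dV_g$. For $p$ at infinity, (2) and (4) give
$$q=n-1-\operatorname{div}_gX,\qquad\int_Mq=\tfrac12m_{VR}. \tag{6}$$
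Under (M), if $p$ converges to a point at infinity, then $X$ converges locally uniformly and $q$ converges in $L^1$. Both follow from dominated convergence.

Positive mass makes $q$ positive where we need it.

**Lemma 3.1.** *Assume (M). Suppose that $E$ avoids a sufficiently large compact set and stays at distance at least 2 from $p$. Suppose also that $\Sigma$ is $C^1$ with $|\nu-N|\le\frac1{2n}$. Then $q\ge\phi/2\ge\omega^2$ on $E$.*

*Proof.* If $N\cdot\partial_r<-\frac1{2n}$ at some $y\in E$, then by $(\ast)$ the geodesic from $y$ toward $o$ never leaves $E$. This is impossible. Now use (3). ∎

## 4. The horoball inequality

In this section $p$ is at infinity. Use half-space coordinates $(x,z)$ with $p=\infty$ and $o=(0,1)$. Then $t=-\log z$ and $\omega=(2z/(1+|x|^2+z^2))^\tau$.

For $E\subset M$ define
$$\Psi(E)=\mathcal E(E)+\int_Eq .$$
By (6), $\Psi$ changes like $P(\Omega)-(n-1)|\Omega|$ under compactly supported changes of $E$. Moreover,
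$$\Psi(E)=\begin{cases}P(E)+(n-1)|E|&\text{if $E$ is bounded,}\\ P(\Omega)-(n-1)|\Omega|+\frac12m_{VR}&\text{if $\Omega$ is bounded.}\end{cases}\tag{7}$$
Since $|X|_g\le1$, the functional $\Psi$ is lower semicontinuous in $L^1_{loc}$.

Call $E$ *admissible* if $\mathcal E(E)<\infty$ and, outside a compact set, $\Sigma$ is $C^1$ with $|\nu-N|\le\frac12$. By Lemma 2.1, every $\Lambda$-minimizer with $\mathcal E<\infty$ is admissible.

**Theorem 4.1.** *Let $E$ be admissible.*

*(a) Under (V) and (E), $\Psi(E)\ge0$.*

*(b) Under (M) and (E), $\Psi(E)\ge\min(\eta_0,\langle E\rangle)$ for a constant $\eta_0>0$.*

*(c) Under (M) alone, $\Psi(E)\ge\langle E\rangle$ if $E\subset\{r\ge R\}$ and $R$ is large.*

We first show that admissible sets can be flattened.

**Lemma 4.2.** *Let $E$ be admissible and $\epsilon>0$.*

*(a) There is a set $E''\subset\mathbb H^n$ that agrees with $E$ outside a compact set and satisfies $\int_{\partial E''}|\nu-N|^2<\epsilon$.*

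*(b) If $E$ is unbounded, there is a set $E'\subset M$ that agrees outside a compact set with $\{z\le z_*\}$ for some $z_*>0$, and satisfies $\Psi(E')<\Psi(E)+\epsilon$ and $\langle E'\rangle>\langle E\rangle-\epsilon$.*

*Proof.* Put $\Theta(z)=-\log z$ if $n=3$, and $\Theta(z)=z^{(3-n)/2}$ if $n\ge4$. A graph $z=\zeta(x)$ satisfies
$$\int|\nu-N|^2dA=2\int\big(\sqrt{1+|\nabla\zeta|^2}-1\big)\zeta^{1-n}dx\le C\int|\nabla\Theta(\zeta)|^2dx. \tag{8}$$
If $|\nabla\zeta|\le1$, the reverse inequality also holds, up to a constant.

Enclose $K$ and the exceptional compact set in a box $\{|x|\le R_1,\ R_1^{-1}\le z\le R_1\}$. Outside the box, by $(\ast)$, segments within $45^\circ$ of the downward direction cannot leave $E$. This has two consequences.

- Over $\{|x|>R_1\}$, $E$ is the subgraph of a function $\zeta$ that is either locally 1-Lipschitz or identically $\infty$.
- $E\cap\{z<R_1^{-1}\}$ is the subgraph of a 1-Lipschitz function $\zeta_1\ge0$ on $\mathbb R^{n-1}$.

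Either $\zeta_1\equiv0$ or $\zeta_1>0$ everywhere. Otherwise, take a ball in $\{\zeta_1>0\}$ whose boundary contains a zero $x_0$. By (8) and the Sobolev or Trudinger inequality, $\zeta_1^{1-n}$ is integrable on this ball. That contradicts $\zeta_1\le|x-x_0|$.

If $\zeta_1\equiv0$, then $E$ is bounded, and we take $E''=\emptyset$. If $\zeta\equiv\infty$, then $\Omega$ is bounded, and we take $E''=\mathbb H^n$ and $E'=E\setminus\{z>z_*\}$ with $z_*$ large.

In the remaining case, $0<\zeta<\infty$. On the annulus $R\le|x|\le2R$, use a cutoff to interpolate between $\Theta(\zeta)$ and its mean value. Make the graph constant inside to obtain $E''$, and constant outside to obtain $E'$. By the Poincaré inequality, the energy (8) on the annulus tends to 0 as $R\to\infty$. The other terms over $\{|x|>R\}$ also tend to 0, since $q\in L^1$ and $\omega^2z^{1-n}\le C|x|^{1-n-2\tau}$. ∎

The next proposition is the only place where (E) is used. Minimizing area minus $(n-1)$ times volume on a toroidal quotient is an idea of Andersson–Cai–Galloway [ACG].

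**Proposition 4.3.** *Assume (E). There is $\Lambda$ with the following property. If $E$ is admissible and $0<\eta<\langle E\rangle$, then there is a $\Lambda$-minimizer $E_\infty\subset M$ with*
$$\langle E_\infty\rangle\le\eta,\qquad\Psi(E_\infty)+\eta-\langle E_\infty\rangle\le\Psi(E).$$

*Proof.* If $E$ is bounded, take $E_\infty=\emptyset$ and use (7). So assume $E$ is unbounded.

*Step 1: a periodic metric.* Let $\varrho=(|x|^2+z^2)^{1/2}$. For large $L$, let $\chi_L$ be a cutoff in $\varrho/L$ that equals 1 for $\varrho\le L$ and 0 for $\varrho\ge2L$. Replace $g$ by $g_L=b+\chi_Lh$, and identify opposite faces of the cube $[-5L,5L]^{n-1}$. Let $Q_L$ be the part $L^{-\alpha}\le z\le5L$ of the resulting manifold, including $K$.

Fix a smooth map $\Phi:M\to\mathbb H^n$ that is constant on some $M_R$, is the identity near infinity, and has Lipschitz constant less than $(n-1)/\tau$. A slow radial stretch has these properties. Put $\varpi=L^{-2\tau}(z\circ\Phi)^\tau$. On $Q_L\cap\{\varrho\ge L/2\}$ we have $\varpi\asymp\omega$. Since $2\tau>n-1$, we can fix $\alpha\in(0,1)$ so small that
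$$\int_{Q_L}\varpi\le CL^{\,n-1-2\tau+\alpha(n-1-\tau)}\to0 .$$

We have $R_{g_L}\ge-n(n-1)-C_2\varpi$ and $|\nabla\varpi|_{g_L}\le(n-1)\varpi$. So
$$\lambda=n-1+C_2\varpi$$
satisfies condition (a) of Lemma 2.3.

Interpolate between $X$ and $N$ using $\chi_L$, and multiply by a factor $1-O(\varpi)$ on $L/2\le\varrho\le4L$. This gives a field $X_L$ on $Q_L$ with $|X_L|_{g_L}\le1$. It equals $X$ for $\varrho\le L/2$ and $N+O(\varpi)$ elsewhere. The function $q_L=\lambda-\operatorname{div}_{g_L}X_L$ satisfies $\int_{Q_L}|q_L-q|\to0$.

*Step 2: minimizers.* Consider sets $F$ that contain $\{z\le L^{-\alpha}\}$ and avoid $O$ and $\{z>5L\}$. Among them, minimize
$$\Psi_L(F)=\int_{\partial F}\big(1-g_L(X_L,\nu_{g_L})\big)+\int_{F\cap Q_L}q_L+\big(\eta-\langle F\rangle_L\big)_+ ,$$
where $\langle F\rangle_L=\int_{F\cap Q_L}\omega^2$ and all integrals use $g_L$. Up to a constant, the first two terms equal $P(\Omega)-\int_{\Omega\cap Q_L}\lambda$, with $\Omega$ the complement of $F$.

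A minimizer $E_L$ exists. It is a $\Lambda$-minimizer, with $\Lambda$ independent of $L$ and $\eta$. The competitors of Lemma 4.2(b) give
$$\limsup_{L\to\infty}\Psi_L(E_L)\le\Psi(E).$$
It suffices to show that $\langle E_L\rangle_L\le\eta$ for large $L$. By lower semicontinuity, any subsequential limit then serves as $E_\infty$.

Suppose instead that $\langle E_L\rangle_L>\eta$ along a sequence. Then $E_L$ meets a fixed compact set $K_1\supset K$ in positive volume. Small changes of $E_L$ do not activate the penalty term.

The hypersurfaces parallel and close to $\partial M$ or to $\{z=5L\}$ have mean curvature less than $\lambda$, for the normal pointing into $Q_L$. Comparison with them shows that $E_L$ avoids a neighborhood of both. Let $W$ be the component of $\operatorname{int}Q_L\setminus E_L$ adjacent to $\{z=5L\}$.

*Step 3: $W$ does not reach $\{z=L^{-\alpha}\}$.* We have $1-g_L(X_L,\nu_{g_L})\ge\frac12|X_L-\nu_{g_L}|_{g_L}^2$. Hence $\int|\nu-N|^2\le C$ on $\partial E_L\setminus K$.

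By Lemma 2.1, the points where $\partial E_L$ fails to be $C^1$ with $|\nu-N|\le\frac12$ lie in a bounded number of unit balls. So there is a layer $t_1\le t\le t_2$ beyond $K_1$ that contains no such point and has $t_2-t_1\ge c\log L$. In this layer, $E_L$ is the subgraph of a 1-Lipschitz function $\zeta$ from the torus to $[e^{-t_2},e^{-t_1}]$. By (8), $\int|\nabla\Theta(\zeta)|^2\le C$.

We claim that $\zeta$ cannot attain both endpoint values. Suppose it does.

- If $n=3$, then $-\log\zeta$ is within 1 of $t_i$ on a disc of radius $e^{-t_i}/2$. Averages over such discs differ from the mean over the torus by $O(\sqrt{\log L})$. So $t_2-t_1\le C\sqrt{\log L}$.
- If $n\ge4$, take an integer $k\in[t_1+1,t_2-2]$. The truncation of $-\log\zeta-k$ to $[0,1]$ equals 0 on one ball of radius $ce^{-k}$ and 1 on another. By the Sobolev inequality, the set $\{k<-\log\zeta<k+1\}$ contributes at least a fixed positive amount to $\int|\nabla\Theta(\zeta)|^2$. So $t_2-t_1\le C$.

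Both conclusions are false for large $L$, which proves the claim.

If $\max\zeta<e^{-t_1}$, the part of $E_L$ on the $K_1$ side of the layer is separated from the rest. Deleting this part lowers $\Psi_L$, because $\lambda>\omega^2$. Therefore $\min\zeta>e^{-t_2}$. So $E_L$ contains a whole level torus, which $W$ cannot cross.

*Step 4: the contradiction.* Let $\partial_+=\partial W\cap\partial E_L$. It meets no obstacle, so it has mean curvature $\lambda$ at its regular points. The rest of $\partial W$, which we call $\partial_-$, consists of $\{z=5L\}$ and components of $\partial M$. The map $x\circ\Phi$ to the torus has degree $\pm1$ on $\partial_-$. This contradicts Lemma 2.3.

If $M$ is not orientable, pass to the orientation cover. Use $x\circ\Phi$ on one lift of the end and a constant map elsewhere. ∎

**Proof of Theorem 4.1.** For (a), Proposition 4.3 gives $\Psi(E)\ge-\int_{E_\infty}|q|$. The right side tends to 0 with $\eta$.

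Now assume (M). We claim that for each $\Lambda$ there is $\eta_0>0$ such that
$$\Psi(F)\ge\langle F\rangle\quad\text{for every $\Lambda$-minimizer $F$ with }\langle F\rangle\le\eta_0. \tag{9}$$
Such an $F$ avoids a large compact set. If (9) fails, then $\mathcal E(F)\le\eta_0+\int_F|q|$ is small. Lemmas 2.1 and 3.1 then give $q\ge\omega^2$ on $F$, so (9) holds after all.

Part (b) follows from (9) and Proposition 4.3. For (c), minimize $\Psi-\langle\cdot\rangle$ among subsets of $\{r\ge R\}$. A minimizer exists and is a $\Lambda$-minimizer, with $\Lambda$ independent of $R$. For large $R$, (9) applies to it. ∎

**Proof of Theorem B.** Take $E=M$ in Theorem 4.1(a) and use (7). This proves the inequality.

Suppose $m_{VR}=0$ under the additional hypotheses. We use the standard variational argument. By [DKM, §3.1], the functional $\mathcal S=\int(R+n(n-1))-m_{VR}$ is differentiable. Its gradient is minus the Einstein tensor with cosmological term.

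Let $k$ be a compactly supported symmetric tensor and $a\in\mathbb R$. For small $|\epsilon|$, find $g_\epsilon=e^{2u}(g+\epsilon k)$, with $u\in C^{2,\alpha}_\tau$, such that
$$e^{2u}\big(R_{g_\epsilon}+n(n-1)\big)=(1+a\epsilon)\big(R_g+n(n-1)\big).$$
This is possible because the linearization in $u$ is the isomorphism $2(n-1)(n-\Delta_g)$. Since $m_{VR}(g_\epsilon)\ge0$, its derivative at $\epsilon=0$ vanishes.

For $k=0$ and $a=1$, that derivative is $\int(R_g+n(n-1))$. So $R_g=-n(n-1)$. Then $\mathcal S$ is stationary in conformal directions, and taking general $k$ shows that $g$ is Einstein. A conformally compact Einstein manifold with round conformal infinity is $\mathbb H^n$, by [LQS] and the boundary regularity theorem of [CDLS]. ∎

## 5. Large isoperimetric regions

From now on we work in the setting of Theorem A or Theorem C. In both cases, Theorem 4.1 gives
$$\Psi(E)\ge\min(\eta_0,\langle E\rangle) \tag{10}$$
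for every $p$ at infinity and every admissible $E$ that respects the obstacle.

For large $v$, the profile $I$ is nondecreasing. Indeed, large coordinate spheres are mean convex, so intersecting a region with $M_R$ does not increase its perimeter.

The profile is also uniformly Lipschitz for large $v$. To see this, flow along a field that equals $\partial_r$ near infinity and vanishes near the obstacle. Volume changes at rate at least $v/2$ and perimeter at rate at most $CP$, while $I(v)\le Cv$.

Consequently, large isoperimetric regions are $\Lambda$-minimizers with a uniform $\Lambda$. They are bounded, and enlarging them never lowers their perimeter.

### An identity

Let $\Omega$ be a bounded region of large volume. Put $\Omega^\flat=(\Omega\cap\{r>R_0\})\cup B_{R_0}\subset\mathbb H^n$. For $p\in\mathbb H^n$, let $B=B_\sigma(p)$ have the same volume as $\Omega^\flat$. Put $\rho=\sinh\sigma$ and $H_\sigma=(n-1)\coth\sigma$, and define
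$$\mathrm{Exc}=\tfrac12\int_{\partial\Omega^\flat}|\nu-N|^2,\qquad \delta=P_b(\Omega^\flat)-P_b(B),\qquad J=\int_{\Omega^\flat\triangle B}|H_p-H_\sigma| .$$
The divergence theorem gives $\mathrm{Exc}=\delta+J$, as in [FJ].

Write (4) as $\operatorname{div}A=\frac12H_\sigma\operatorname{tr}h+\beta-q^0$. Then
$$|\beta|\le C\omega\big(|H_p-H_\sigma|+\rho^{-2}\big),\qquad|H_p-H_\sigma|\ge c\rho^{-2}\min(1,|t-\sigma|). \tag{11}$$

Let $f=(\cosh\sigma-V)/\sinh\sigma$, a multiple of the Miao–Tam potential [MT]. On $\partial B$ we have $U(f)=-2Y$. So (1) gives
$$\int_B(\beta-q^0)=\tfrac12\int_{\partial B}\operatorname{tr}_{\partial B}h-\tfrac12H_\sigma\int_B\operatorname{tr}h=-\tfrac12\int_BfD. \tag{12}$$
From $\operatorname{div}T=VD$ and Fubini's theorem,
$$\int_{B^c}q^0=\tfrac12\int VD\,\arctan\frac1{\sinh\max(t,\sigma)}. \tag{13}$$
Hence (12) minus (13) equals $-\frac12\int D+O(\rho^{-2})$. If $p$ stays bounded, (13) equals $(\mu\cosh d(o,p)+o(1))/(2\rho)$.

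**Lemma 5.1.** *Put $\mathcal J(\Omega)=P(\Omega)-I_b(|\Omega|)+\frac12m_{VR}$. Then*
$$\mathcal J(\Omega)=\mathcal E(E)-J+\int_Eq+O\Big(\rho^{-2}+\int_{\Omega^\flat\triangle B}|\beta|\Big).$$

*Proof.* By the definitions in Section 3,
$$P(\Omega)=\mathcal E(E)+\int_{\Omega^\flat}\operatorname{div}(N+A)+\int_{E\setminus K}\operatorname{div}G,\qquad|\Omega|=\int_{\Omega^\flat}(1+\tfrac12\operatorname{tr}h)+c_0-\int_Ej .$$
By rearrangement, $|\Omega|-|B|_b=O(\rho^{n-1-\tau})$. Since $I_b''=O(\rho^{-n-1})$,
$$I_b(|\Omega|)=P_b(B)+H_\sigma(|\Omega|-|B|_b)+O(\rho^{-3}).$$
Also $\int_{\Omega^\flat}(H_p-H_\sigma)=P_b(B)-H_\sigma|B|_b-J$. Combine these identities with (2), (12) and (13). ∎

Applying the lemma to coordinate balls about $o$ gives
$$I(v)\le I_b(v)-\tfrac12m_{VR}+\frac{\mu+o(1)}{2\sinh\sigma(v)}. \tag{14}$$

### Centering

**Proposition 5.2.** *Let $\Omega$ run through a sequence of isoperimetric regions with $|\Omega|\to\infty$. Choose $p$ for $\Omega^\flat$ by Lemma 2.2. Then $E$ leaves every compact set, $\Sigma$ is eventually $C^1$, and*
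$$\sup_\Sigma|\nu-N|\to0,\qquad p\to o,\qquad\mathrm{Exc}=o(\rho^{-1}),\qquad\mathcal J(\Omega)=\frac{\mu+o(1)}{2\rho}.$$

*Proof.* We pass to subsequences freely.

*Step 1: the excess is bounded.* Fix a large compact set $K'$. Let $\iota=0$ if $E\cap K'=\emptyset$, and $\iota=1$ otherwise.

Where $|\nu-N|\le\frac12$, we have $|\nu-N|\le2|\nu^\perp|$. By Lemma 2.1(ii) and the area bounds, the rest of $\partial\Omega^\flat$ has area at most $C\int|\nu^\perp|^2+C\iota$. So Lemma 2.2 gives $\mathrm{Exc}\le C\delta+C\iota$. Together with (5), for any $\epsilon>0$,
$$J\le(1-c)\,\mathrm{Exc}+C\iota,\qquad\mathcal E(E)\ge(1-\epsilon)\,\mathrm{Exc}-C_\epsilon\langle E\rangle-C\iota. \tag{15}$$

By (11), outside a compact set $K_\epsilon$ we have $|\beta|\le\epsilon|H_p-H_\sigma|$, except on the shell $|t-\sigma|\le C_\epsilon\omega\le1$. The integral of $|\beta|$ over this shell is at most $C_\epsilon\rho^{-2}\int_{\partial B}\omega^2\le C_\epsilon\rho^{-2}$. Therefore
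$$\int_{\Omega^\flat\triangle B}|\beta|\le\epsilon J+C_\epsilon\rho^{-2}+C\int_{K_\epsilon\cap E\setminus K}|H_p-H_\sigma|. \tag{16}$$
The last term is bounded, and so is $\int|q|$. Lemma 5.1 and (14)–(16) now give $\mathrm{Exc}\le C$.

*Step 2: $E$ leaves every compact set.* Let $E\to E_\infty$ in $L^1_{loc}$. By the density bounds, it suffices to show that $E_\infty=\emptyset$. By Lemma 2.1, $|\nu-N|\le\frac12$ on $\partial E_\infty$ outside a compact set.

Suppose first that $p$ converges in $\mathbb H^n$. Then $J\le C$ gives $\int_{E_\infty\setminus K}e^{-2t}<\infty$. If $E_\infty$ were unbounded, it would contain a solid geodesic cone by $(\ast)$. Since $n\ge3$, the integral over that cone diverges. If $E_\infty$ were bounded and nonempty, $E$ would have a bounded part separated from the rest. Filling in this part would lower the perimeter of $\Omega$. So $E_\infty=\emptyset$.

Suppose next that $p$ converges to a point at infinity. Then $E_\infty$ is admissible. We claim that
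$$\liminf\big(\mathcal E(E)-J\big)\ge\mathcal E(E_\infty). \tag{17}$$
Take $E''$ for $E_\infty$ from Lemma 4.2(a). Choose a large generic radius $R$. Let $\Omega'$ equal the complement of $E''$ inside $B_R(o)$, and $\Omega^\flat$ outside. The seam has area $o(1)$ along a subsequence.

Since $|\Omega'|_b=|B|_b+O(1)$, the isoperimetric inequality in $\mathbb H^n$ gives
$$P_b(\Omega')-H_\sigma|\Omega'|_b\ge P_b(B)-H_\sigma|B|_b-o(1).$$
Since $H_p-H_\sigma\to0$ on $B_R(o)$, it follows that
$$\tfrac12\int_{\partial\Omega'}|\nu-N|^2=P_b(\Omega')-\int_{\Omega'}H_p\ge J-o(1).$$
By (5), Step 1 and the Cauchy–Schwarz inequality, the part of $\mathcal E(E)$ outside $M_R$ is then at least $J-2\epsilon-o(1)$, provided $R$ is large. The part inside $M_R$ is lower semicontinuous. This proves (17).

Lemma 5.1, (14), (16) and (17) give $\Psi(E_\infty)\le0$. By (10), $E_\infty=\emptyset$.

*Step 3: the center.* Now $\iota=0$, and the last term of (16) vanishes. Hence
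$$c\,\mathrm{Exc}+\int_Eq-C\langle E\rangle-C\rho^{-2}\le\mathcal J(\Omega)\le\frac{\mu+o(1)}{2\rho}. \tag{18}$$
Since $\int_E|q|+\langle E\rangle\to0$, we get $\mathrm{Exc}\to0$. Lemma 2.1 gives $\sup|\nu-N|\to0$. Since $J\to0$, the density bounds keep $E$ at distance at least 2 from $p$. So $q\ge\phi/2$ on $E$ by Lemma 3.1, and therefore $\langle E\rangle=o(\int_Eq)$.

Inequality (18) now gives $\mathrm{Exc}+\int_E\phi\le C/\rho$. Splitting at $|t-\sigma|=\rho^{-1/2}$ and using (11),
$$|\Omega^\flat\triangle B|_b\le C\rho^{n-3/2}+C\rho^{5/2}J=o(\rho^{n-1}).$$
The bound on $\int_E\phi$ shows that $\Omega^\flat$ contains half of $B_{\sigma-a}(o)$ for a large fixed $a$. Hence $|B\cap B_\sigma(o)|_b\ge c\rho^{n-1}$, which forces $p$ to stay bounded. Finally, by (13),
$$\int_Eq\ \ge\ \int_{B^c}q-C\rho^{-n}|\Omega^\flat\setminus B|_b=\frac{\mu\cosh d(o,p)+o(1)}{2\rho}.$$
Inserting this into (18) proves the remaining assertions. ∎

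### Existence

Split a minimizing sequence into its convergent and divergent parts, as in [RR]. Since $g\to b$ at infinity, this gives
$$I(v)=P(\Omega)+I_b(v-v_1),$$
where $\Omega$ is isoperimetric for its own volume $v_1\le v$. Suppose that $v_1<v$ along a sequence $v\to\infty$.

If $v_1$ stays bounded, (14) gives $P(\Omega)-(n-1)v_1+\frac12m_{VR}\le o(1)$. But (7) and (10), applied to $\Omega\cap M_R$ as $R\to\infty$, bound the left side below by a positive constant.

If $v_1\to\infty$, Proposition 5.2 and (14) give $I_b(v_1)+I_b(v-v_1)-I_b(v)\le o(1)$. By strict concavity of $I_b$, we get $v-v_1\to0$. Then
$$I_b(v-v_1)=I(v)-I(v_1)\le C(v-v_1),$$
which is false for small $v-v_1>0$.

So isoperimetric regions exist for all large volumes. Proposition 5.2 gives statement 3 of Theorems A and C.

## 6. Uniqueness and the foliation

We show that all isoperimetric regions of a given large volume lie in a convex set of graphs on which the perimeter is strictly convex.

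### Coordinates

Fix a large $v$. Put $\sigma_0=\sigma(v)$, and from now on let $\rho=\sinh\sigma_0$. Let $S$ be the round sphere of radius $\rho$, with the norm
$$\|w\|^2=\int_S|\nabla w|^2+\rho^{-2}w^2.$$
By scaling, the Sobolev inequality reads
$$\|w\|_{L^8}^2\le C\rho^{1/2}\|w\|^2\quad(n=3),\qquad\|w\|^2_{L^{2(n-1)/(n-3)}}\le C\|w\|^2\quad(n\ge4). \tag{19}$$

For small $a=(a_0,a')\in\mathbb R\times\mathbb R^n$, let $B_a$ be the ball of radius $\sigma=\sigma_0+a_0$ about $p=\exp_oa'$. Write its boundary as $r=\sigma_0+u_a(\theta)$. The function $u_a(\theta)$ is smooth in $(a,\theta)\in\mathbb R^{n+1}\times S^{n-1}$, uniformly in $\rho$. At $a=0$ we have $\partial_au_a=(1,\theta)$.

By Proposition 5.2, an isoperimetric boundary enclosing a volume within 1 of $v$ is a radial graph. Regard $t-\sigma$ on this graph as a function on $S$, and let $y$ be its truncation to $[-1,1]$. Then
$$\sup|\nabla y|=o(1),\qquad\|y\|^2\le C(\mathrm{Exc}+J)=o(\rho^{-1}).$$
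With (19), this gives $\sup|y|=o(1)$.

So the boundary has the form $r=\sigma_0+u_a+w$, where $w$ satisfies the same bounds as $y$. By the inverse function theorem, we may adjust $a$ so that $w\perp1,\theta^1,\dots,\theta^n$. Thus all these boundaries lie in the convex set
$$\mathcal N=\big\{(a,w):\ w\perp1,\theta^i,\ \ |a_0|<\sqrt\epsilon,\ \ |a'|+\sup(|w|+|\nabla w|)+\rho\|w\|^2<\epsilon\big\},$$
where $\epsilon=\epsilon(v)$ tends to 0 sufficiently slowly. This proves the centering claim in statement 2.

### Convexity

Measure tangent vectors to $\mathcal N$ by $|\dot a|+\rho^{1/2}\|\dot w\|$. Call a function on $\mathcal N$ *negligible* if its first and second derivatives are uniformly $o(\rho^{-1})$ in this norm. Put
$$Q(w)=\tfrac12\int_S|\nabla w|^2-(n-1)\rho^{-2}w^2 .$$
For $w\perp1,\theta^i$, we have $Q(w)\ge c\|w\|^2$.

**Proposition 6.1.** *On $\mathcal N$,*
$$F:=P(\Omega)-I_b(|\Omega|)=\frac\mu{2\rho}e^{-a_0}\cosh|a'|+Q(w)+\text{negligible}.$$
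*Moreover, $\sigma(|\Omega|)-\sigma_0-a_0$ is $o(1)$, together with its first two derivatives.*

*Proof.* Put $\Xi=(w/\rho,\nabla w)$. For a unit tangent vector, put $m=|\dot a|+|\dot w|+|\nabla\dot w|$. Then
$$\|1+m\|_{L^2}\le C\rho^{(n-1)/2},\qquad\|\dot\Xi\|_{L^2}\le\rho^{-1/2},\qquad\|(1+m)\Xi\|_{L^2}=o(\rho^{-1/2}).$$
The last bound follows from Hölder's inequality, (19), and the bounds $\sup|\Xi|\le\epsilon$ and $\|\Xi\|_{L^2}^2\le\epsilon/\rho$.

These bounds show that integrals over $S$ of the following three types are negligible. Here $C^2$ refers to the variables $(a,w,\nabla w)$ at fixed $\theta$.

1. A function that is $o(\rho^{-n})$ in $C^2$.
2. $\ell\cdot\Xi$, where $\ell=O(\rho^{-\tau})$ in $C^2$. Its derivatives are at most $C\rho^{-\tau}(1+m)(|\dot\Xi|+m|\Xi|)$, which has integral $O(\rho^{n/2-\tau-1})$.
3. $\mathcal B[\Xi,\Xi]$, where $\mathcal B$ is bounded in $C^2$ and vanishes at $(a,w,\nabla w)=0$. Its derivatives are at most $o(1)|\dot\Xi|^2+C(1+m)|\Xi||\dot\Xi|+C(1+m)^2|\Xi|^2$.

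Let $\mathcal D=|\Omega|-|B_a|_b$. We have $F=F_1+F_2+F_3-F_4$, where
$$\begin{aligned}F_1&=P_b(\Omega^\flat)-P_b(B_a)-H_\sigma\big(|\Omega^\flat|_b-|B_a|_b\big),\\ F_2&=\tfrac12\int_\Sigma\operatorname{tr}_\Sigma h-\tfrac12H_\sigma\int_{\Omega^\flat}\operatorname{tr}h,\\ F_3&=P(\Omega)-P_b(\Omega^\flat)-\tfrac12\int_\Sigma\operatorname{tr}_\Sigma h-H_\sigma\Big(c_0-\int_Ej\Big),\\ F_4&=I_b(|\Omega|)-I_b(|B_a|_b)-H_\sigma\mathcal D .\end{aligned}$$

*The term $F_1$.* Expand the integrand by Taylor's formula about $u_a$. The linear term integrates to zero, because $\partial B_a$ has mean curvature $H_\sigma$.

The integrand is a sum of two parts. One depends only on $u=u_a+w$, and its $u$-derivatives are $O(\rho^{-2})$. The other is smooth and vanishes to second order at $\nabla u=0$. Since $\nabla u_a=O(\rho^{-1})$, the remainder is a quadratic form in $\Xi$ with uniformly smooth coefficients. At $(a,w,\nabla w)=0$, these are the coefficients of $Q$. So $F_1-Q$ is of type 3.

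*The term $F_2$.* Here we replace $Z$ by
$$\frac{(N\cdot\partial_r)\,\mathcal Z_oW-(N\cdot\mathcal Z_oW)\,\partial_r}{2V},\qquad W=U(V)-T .$$
This field is again orthogonal to $N$. Polar coordinates about $o$ show that its divergence is again $W\cdot N/(2V)$, so (4) still holds.

With this choice, $A$ is $O(\rho^{-\tau})$ near $\Sigma$, together with two derivatives in $(p,r)$ at fixed $\theta$. Indeed, $W$ is linear in $V$, the field $T'$ is radial at infinity, and $\mathcal Z_o$ gains one radial derivative. By (12),
$$F_2=-\tfrac12\int_{B_a}fD-\int_\Sigma\big(\tfrac12h(\nu+N)+A\big)\cdot(\nu-N)+\Big(\int_{\Omega^\flat}-\int_{B_a}\Big)(\beta-q^0).$$

The field $N$ is normal to the spheres concentric with $B_a$. So $\nu-N$ is a uniformly smooth matrix applied to $\Xi$, and the second term is of type 2. In the third term, the contributions of $\beta$ and $U_\phi$ are of type 2, and that of $T'$ is of type 1.

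The first term equals
$$-\tfrac12\coth\sigma\int D+\frac{\mu\cosh|a'|}{2\sinh\sigma}+\tfrac12\int_{B_a^c}fD .$$
Since $f=0$ on $\partial B_a$ and $D=O(\omega^2)$, the first two $a$-derivatives of the last integral are $O(\rho^{n-1-2\tau})$. Those of $\coth\sigma$ are $O(\rho^{-2})$. So $F_2$ gives the stated mass term, up to a negligible error.

*The term $F_3$.* It is of type 1, apart from the negligible function $H_\sigma c_0$.

*The term $F_4$.* Since $\int_Sw=0$, we can write
$$|\Omega^\flat|_b-|B_a|_b=\int_Sk\,w,$$
where $k$ is uniformly smooth and vanishes at $(a,w)=0$. The rest of $\mathcal D$ is $O(\rho^{n-1-\tau})$, with two derivatives. By the $L^2$ bounds above, $\rho^{-n/2}\mathcal D$ and its first derivative are $o(1)$, and its second derivative is bounded.

Now $F_4$ is $\rho^{-n-1}\mathcal D^2$ times a uniformly smooth function of $(a_0,\rho^{1-n}\mathcal D)$. Hence it is negligible. The same bounds on $\mathcal D$ prove the last assertion of the proposition. ∎

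### End of the proof of Theorems A and C

By Proposition 6.1, we may use $\varsigma=\sigma(|\Omega|)-\sigma_0$ as a coordinate in place of $a_0$. In these coordinates,
$$\rho F=\tfrac\mu2e^{-\varsigma}\cosh|a'|+\rho\,Q(w)+(\text{a term whose first two derivatives are }o(1)).$$
For each fixed volume near $v$, this is a uniformly convex function of $(a',w)$ on a convex set. It therefore has at most one critical point. So the isoperimetric region is unique and strictly volume-preserving stable. Its boundary is smooth by elliptic regularity.

By strict stability and the implicit function theorem, $\partial\Omega_v$ lies in a smooth family of CMC graphs parametrized by volume. These are critical points in $\mathcal N$, so they are the isoperimetric boundaries.

Differentiate the critical point equation in $\varsigma$. The mixed derivatives are $o(1)$, so
$$\dot a_0=1+o(1),\qquad|\dot a'|+\rho^{1/2}\|\dot w\|=o(1).$$
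By (19), the normal speed $\psi$ of the family tends to 1 in $L^2$, uniformly on unit balls of $\Sigma$. It solves
$$\Delta_\Sigma\psi+\big(|\mathrm{II}|^2+\operatorname{Ric}(\nu_g,\nu_g)\big)\psi=\text{const}.$$
By Schauder estimates, unit pieces of $\Sigma$ converge in $C^2$ to pieces of horospheres. So the potential in this equation tends to 0 uniformly. Testing with a bump function shows that the constant tends to 0 as well. Interior estimates then give $\psi\to1$ uniformly.

Thus the leaves move strictly outward as $v$ increases. They also leave every compact set, so they foliate the end. ∎
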